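\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,theorem,fullpage,titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{3pt}{}

\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill}$\Box$\vspace{1ex}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\rD}{{\rm D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bV}{{\bf V}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\dv}{{\rm div}}
\newcommand{\prim}{{\rm prim}}
\newcommand{\fin}{{\rm fin}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\theoremstyle{change}
{\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem.}[subsection]
\newtheorem{cor}[thm]{Corollary.}
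\newtheorem{lem}[thm]{Lemma.}
\newtheorem{prop}[thm]{Proposition.}}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition.}
\newtheorem{rem}[thm]{Remark.}}
\numberwithin{equation}{section}

\title{On convolution determinants and the Hodge conjecture\\ for the Dwork family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Hodge conjecture for the very general Dwork hypersurface in every dimension. More precisely, on any smooth member of a generalized Dwork family, each rational cohomology class with finite monodromy orbit is algebraic. The proof rests on a motivic product formula for the determinant, with respect to multiplicative convolution, of a local system with finite monodromy. Up to Gamma factors and Kummer constituents, this formula identifies the motive of an algebraic hypergeometric function with an Artin motive.
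\end{abstract}

\tableofcontents

\section*{Introduction}

Consider positive integers $w_1,\ldots,w_r$ ($r\geq 3$) with sum $d$, and the {\it generalized Dwork family} of complex hypersurfaces
$$X_\psi:\quad x_1^d+\cdots+x_r^d+\psi\, x_1^{w_1}\cdots x_r^{w_r}=0\qquad\textrm{in }\PP^{r-1}.$$
The Dwork family proper is the case $w_1=\cdots=w_r=1$. A finite group of diagonal matrices acts on each member, and its eigenspaces in the primitive cohomology are hypergeometric local systems (cf.~\cite{KatzDwork}). In even dimension some of them may have finite monodromy, and these give Hodge classes on every smooth member. On the Dwork quartic they account for the Picard number $19$. On the Dwork sextic fourfold they span a space of dimension $1170$, and in degree $30$ the Weyl group of $E_8$ occurs among the hypergeometric groups (Rem.~\ref{remexamples}). Finiteness of the monodromy is decided by the interlacing criterion of Beukers and Heckman \cite{BH}, which does not produce algebraic cycles.\\

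The Hodge conjecture for the Fermat hypersurface $X_0$ was studied in \cite{Shioda}, \cite{Aoki}, \cite{MMRV}, and it follows in general from the theorem on CM abelian varieties in the recent preprint \cite{OpenAI1}. Very general diagonal complete intersections of at most two equations are treated in \cite{OpenAI2}. But a cycle on $X_0$ need not deform, and the passage from $X_0$ to $X_\psi$ is a case of Grothendieck's variational Hodge conjecture. To our knowledge it was open for the Dwork family in even degree $d\geq 6$.\\

This article constructs the missing cycles. We obtain the following results:
\begin{enumerate}
\item On every smooth $X_\psi$, each rational class with finite monodromy orbit is algebraic (Thm.~\ref{thmmain}). Hence the Hodge conjecture holds for $X_\psi$ for all $\psi$ outside a countable set. For fixed $\ell$, the $\ell$-adic Tate conjecture holds for all but finitely many algebraic $\psi$ of bounded degree (Cor.~\ref{corhodge}). These statements do not use \cite{OpenAI1}.
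\item If an arbitrary nonsingular form in further variables is added to the equation, then parallel transport of classes with finite orbit is still induced by algebraic correspondences (Thm.~\ref{thmvar}). Combined with \cite{OpenAI1}, this gives the Hodge conjecture for very general deformations of a Fermat hypersurface by monomials in disjoint sets of variables (Cor.~\ref{cormany}).
\item Both results come from a motivic product formula (Thm.~\ref{thmproduct}). For a local system with finite monodromy on an open subset of $\GG_m$, the top exterior power with respect to convolution is a product of Gamma motives, determined by the local exponents.
\end{enumerate}
A hypergeometric sheaf has rank one with respect to convolution, so it is its own determinant. This is why a formula for determinants suffices, and why the classification of the finite hypergeometric groups is not needed. We make no claim about the additional Hodge classes which may occur on countably many special members.\\

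For $D$-modules and $\ell$-adic sheaves, convolution determinants were computed by Loeser and Sabbah \cite{LS} and by Gabber and Loeser \cite{GL}. The quotient by negligible objects comes from \cite{GL}, and the use of an additive variable to encode exponentials follows \cite{KatzESDE} and \cite{KS}. To work with motives we use Deligne's proof of the product formula in rank one by symmetric powers (see his letter in \cite{BE}), followed by Brauer induction as in \cite{DeligneConst}. Schoen \cite{Schoen} used the same geometry of symmetric powers to construct cycles on self-products of a curve. Cycle-theoretic forms of the multiplication formula for individual Gau{\ss} and Jacobi sums are due to Aoki \cite{Aoki} and to Otsubo and Yamazaki \cite{OY}.

\section{General notation and conventions}

\subsection{General notation.} Varieties are separated and of finite type over $\CC$. Let $\Lambda=\overline{\QQ}\subset\CC$. For a variety $Y$, or the spectrum of a field containing $\CC$, let $\rD(Y)$ be the category of constructible Beilinson motives over $Y$ with coefficients in $\Lambda$ (\cite{Ayoub}, \cite{CD}). These categories are triangulated and idempotent complete. They support the six operations, with localization triangles, base change, the projection formula and the K\"unneth formula for $f_!$. On varieties, the Betti realization commutes with these operations \cite{AyoubBetti}. We use two further standard facts:
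\begin{enumerate}
\item If $p:Y\to Y_0$ is a torsor under a vector bundle of rank $\rho$, then $p_*p^*K=K$ and $p_!p^*K=K(-\rho)[-2\rho]$.
\item If $q:Y\to Y/G$ is the quotient of a smooth quasi-projective variety by a finite group, then $(q_*\Lambda)^G=\Lambda$.
\end{enumerate}
A {\it thick} subcategory is a full triangulated subcategory closed under direct summands.

\subsection{Remarks on Chow motives.} Let $F\supseteq\CC$ be a field. The category ${\rm Chow}(F)$ of Chow motives with coefficients in $\Lambda$ is a full subcategory of $\rD(F)$ and generates it as a thick subcategory. The motive of a smooth projective $p:X\to{\rm Spec}\,F$ is $h(X)=p_*\Lambda$. There is an exact weight complex functor from $\rD(F)$ to the homotopy category $K^b({\rm Chow}(F))$, which places a Chow motive in degree zero (\cite{Bondarko}, Section~6).

\begin{lem}\label{lemweight} Let $\mathcal{B}$ be a collection of Chow motives over $F$. If a Chow motive $M$ lies in the thick subcategory of $\rD(F)$ generated by $\mathcal{B}$, then $M$ is a direct summand of a finite direct sum of members of $\mathcal{B}$.
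\end{lem}

\proof By the weight complex functor, $M$ is a retract in $K^b({\rm Chow}(F))$ of a complex whose terms are finite sums of members of $\mathcal{B}$. Since $M$ is concentrated in degree zero, its identity factors through the term of degree zero. \Endproof

\subsection{Kummer motives and finite monodromy.}\label{secfinite} A local system of $\Lambda$-vector spaces with finite monodromy is given by a representation $V_0$ of the group $G$ of a finite \'etale Galois cover $q$. It defines the motive $(q_*\Lambda\otimes V_0)^G$, denoted by the same letter as the local system. This is compatible with tensor products, inverse images and finite \'etale direct images.

For $a\in\QQ/\ZZ$, the {\it Kummer} local system $L_a$ on $\GG_m$ has rank one and monodromy $e^{2\pi ia}$ around $0$. We write $L_a(f)=f^*L_a$. For a tuple $\alpha=(\alpha_i)$ we write $L_\alpha=\bigotimes_i L_{\alpha_i}(z_i)$. If $[m]$ is the $m$-th power map, $m\neq 0$, then
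\begin{equation}\label{eqkummer} [m]_*L_\alpha=\bigoplus_{ma=\alpha}L_a\qquad(\alpha\in\QQ/\ZZ).\end{equation}
Translations act trivially on the motive of $\GG_m$. Hence the direct image with compact support of $L_a$ to a point vanishes for $a\neq 0$. A rank-one local system on a curve has {\it exponent} $a$ at a point if it is isomorphic there to $L_a(u)$ for a local coordinate $u$.

Let $V$ be a local system with finite monodromy group $G$ on a dense open $j:U\hookrightarrow\GG_m$. Write $V\simeq\bigoplus L_{a_i}$ near $0$ and $V\simeq\bigoplus L_{b_i}$ near $\infty$, and let $I_x$ be the local monodromy group at $x$. We set
$$\dv(V)=\sum_i[a_i]-\sum_i[b_i]\in\ZZ[\QQ/\ZZ],\qquad N(V)=-\chi(\GG_m,j_*V)=\sum_{x\in\GG_m}{\rm codim}\,V^{I_x}\geq 0.$$
If $q:\widetilde{C}\to\GG_m$ is the normalization of $\GG_m$ in the $G$-cover of $U$, then the motive
$$\bV=(q_*\Lambda\otimes V_0)^G\in\rD(\GG_m)$$
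has realization $j_*V$.

\section{Convolution of motives}

\subsection{Basic definitions.} Let $\GG=\GG_a\times\GG_m$, with group law $\mu$ and projections $\pr_1,\pr_2$. The {\it convolution} $K*K'=\mu_!(K\boxtimes K')$ makes $\rD(\GG)$ a symmetric monoidal category. Below, $\prod$ applied to objects always means convolution. We regard $\rD(\GG_a)$ and $\rD(\GG_m)$ as subcategories by means of the subgroups $\GG_a\times 1$ and $0\times\GG_m$. Thus $E*K=E\boxtimes K$ for $E\in\rD(\GG_a)$ and $K\in\rD(\GG_m)$. The motive $\Lambda$ supported at $(0,c)$ is denoted $\delta_c$, so that $\delta_1$ is the unit.

For a morphism $(h,f):Y\to\GG$ and a rank-one local system $L$ of finite order on $Y$ we put
$$\langle Y,h,f,L\rangle=(h,f)_!L,$$
omitting $L$ if it is trivial. By the K\"unneth formula,
$$\langle Y,h,f,L\rangle*\langle Y',h',f',L'\rangle=\langle Y\times Y',h+h',ff',L\boxtimes L'\rangle.$$

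\begin{defn} An object of $\rD(\GG)$ is {\it negligible} if it lies in the thick subcategory generated by the objects $\pr_2^*K$ and $E\boxtimes L_a$, where $K\in\rD(\GG_m)$, $E\in\rD(\GG_a)$ and $a\in\QQ/\ZZ$. We write $K\approx K'$ if $K$ and $K'$ become isomorphic in the Verdier quotient of $\rD(\GG)$ by the negligible objects.
\end{defn}

Base change and the projection formula give
$$(\pr_2^*K)*K'=\pr_2^*(K*\pr_{2!}K'),\qquad (E\boxtimes L_a)*K'=\big(E*\pr_{1!}(K'\otimes\pr_2^*L_{-a})\big)\boxtimes L_a.$$
So the negligible objects form an ideal, and convolution descends to the quotient. The word {\it invertible} always refers to this quotient.

\begin{lem}\label{lemnegl}
\begin{enumerate}
\item[(i)] Let $Y\to Y_0$ be a vector bundle of rank $\rho$. Suppose that $f$ and $L$ come from $Y_0$ and that $h=h_0+l$, where $h_0$ comes from $Y_0$ and $l$ is linear on the fibres. Let $Z\subseteq Y_0$ be the locus over which $l$ vanishes. Then
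$$\langle Y,h,f,L\rangle\approx\langle Z,h_0,f,L\rangle(-\rho)[-2\rho].$$
\item[(ii)] Suppose that $\GG_m$ acts on $Y$ with $h(\lambda y)=h(y)$ and $f(\lambda y)=\lambda^\gamma f(y)$, where $\gamma\neq 0$. Then $\langle Y,h,f,L\rangle\approx 0$.
\end{enumerate}
\end{lem}

\proof (i) Over $Y_0\setminus Z$, the function $h$ makes $Y$ a torsor under a vector bundle on $\GG_a\times(Y_0\setminus Z)$. So this part of $Y$ contributes an object $\pr_2^*K$. The part over $Z$ contributes the right hand side, and the claim follows from the localization triangle.

(ii) Let $Y_1=f^{-1}(1)$. The action map $\GG_m\times Y_1\to Y$ is the base change of $[\gamma]$ by $f$, hence finite, \'etale and surjective. For each connected component $Y'$ of $Y_1$, the inverse image of $L$ on $\GG_m\times Y'$ has the form $L_a\boxtimes L'$. So $\langle Y,h,f,L\rangle$ is a direct summand of a sum of objects $h_!L'\boxtimes[\gamma]_*L_a$. These are negligible by \eqref{eqkummer}. \Endproof

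To return from $\GG$ to $\GG_m$ we use the exact functor
$$\Phi:\rD(\GG)\to\rD(\GG_m),\quad K\mapsto\pr_{2*}u_!u^*K,\qquad\textrm{where } u:(\GG_a\setminus\{1\})\times\GG_m\hookrightarrow\GG.$$
For $E\in\rD(\GG_a)$ let $P_E\in\rD(\CC)$ be given by the same formula over a point. It is the cohomology of $\GG_a$ relative to $\{1\}$ with coefficients in $E$.

\begin{lem}\label{lemphi} For $K\in\rD(\GG_m)$ one has $\Phi(K)=K$ and $\Phi(\pr_2^*K)=0$. If the restriction of $K$ to an open subset $U$ is a local system with finite monodromy, then $\Phi(E\boxtimes K)|_U=P_E\otimes K|_U$. In the Betti realization this holds for any local system. In particular, $\Phi$ maps negligible objects into the thick subcategory generated by the $P\otimes L_a$ with $P\in{\rm Chow}(\CC)$.
\end{lem}

\proof The first formula holds since $K$ is supported on $0\times\GG_m$. The second is homotopy invariance. The third follows from smooth base change and the projection formula for the dualizable object $K|_U$. \Endproof

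\subsection{Exterior powers.} Let $\ext^kK\in\rD(\GG)$ be the image of the antisymmetrizer on the $k$-th convolution power of $K$. Let $C^\circ$ be a smooth curve. For $L$ of rank one, the stabilizers of the symmetric group act trivially on the fibres of $L^{\boxtimes k}$. So $L^{\boxtimes k}$ descends to a local system $L^{(k)}$ on $\Sym^kC^\circ$. The sign rule for the shift and Section~1.1 give
\begin{equation}\label{eqsym}
\ext^k\big(\langle C^\circ,h,f,L\rangle[1]\big)=\Big\langle\Sym^kC^\circ,\ \sum_ih(x_i),\ \prod_if(x_i),\ L^{(k)}\Big\rangle[k].
\end{equation}

\begin{defn} An object $K\in\rD(\GG)$ has {\it convolution rank} $N\geq 0$ if $\ext^{N+1}K\approx 0$ and if $\det K:=\ext^NK$ is invertible.
\end{defn}

In this case $\ext^kK\approx 0$ for all $k>N$, because $\ext^{k+1}K$ is a summand of $K*\ext^kK$.

\begin{lem}\label{lemrank} Let $K=K'\oplus K''$, let $K'$ have convolution rank $N'$, and let $N''\geq 0$. Then $K''$ has convolution rank $N''$ if and only if $K$ has convolution rank $N'+N''$. In this case $\det K\approx\det K'*\det K''$.
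\end{lem}

\proof One has $\ext^kK=\bigoplus_{i+j=k}\ext^iK'*\ext^jK''$. If $\ext^{N'+N''+1}K\approx 0$, then its summand $\det K'*\ext^{N''+1}K''$ is negligible, and so $\ext^{N''+1}K''\approx 0$. The converse is immediate. When these conditions hold, the same formula gives $\ext^{N'+N''}K\approx\det K'*\ext^{N''}K''$, and the claim follows. \Endproof

\subsection{Gamma motives.} For $\gamma\in\ZZ$ and $\alpha\in\QQ/\ZZ$ we define
$$\Gamma(\gamma,\alpha)=\langle\GG_m,z,z^\gamma,L_\alpha\rangle[1].$$
It plays the role of the function $\Gamma(\gamma s+\alpha)$ of a Mellin variable $s$. The objects $\Gamma(0,\alpha)$ lie in $\rD(\GG_a)$, and $\Gamma(0,0)\approx\delta_1$ by localization.

For a finite set $S$ with $|S|\geq 2$, let $T_S=\GG_m^S/\GG_m$, with homogeneous coordinates $z_x$ ($x\in S$). Let $H_S\subset T_S$ be given by $\sum z_x=0$.

\begin{lem}\label{lemjacobi} Let $(\gamma_x,\alpha_x)_{x\in S}$ be pairs, not all zero, with $\sum\gamma_x=0$ and $\sum\alpha_x=0$. Then
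$$\prod_{x\in S}\Gamma(\gamma_x,\alpha_x)\approx\langle H_S,0,z^\gamma,L_\alpha\rangle(-1)[\,|S|-2\,].$$
In particular, all Gamma motives are invertible, and for $(\gamma,\alpha)\neq(0,0)$
\begin{equation}\label{eqreflection} \Gamma(\gamma,\alpha)*\Gamma(-\gamma,-\alpha)\approx\delta_{(-1)^\gamma}(-1).\end{equation}
\end{lem}

\proof The product is $\langle\GG_m^S,\sum z_x,z^\gamma,L_\alpha\rangle[\,|S|\,]$. The torus $\GG_m^S$ is the complement of the zero section in a line bundle over $T_S$. The function $\sum z_x$ is linear on the fibres, while $z^\gamma$ and $L_\alpha$ come from $T_S$. The zero section contributes $\langle T_S,0,z^\gamma,L_\alpha\rangle$. If $\gamma\neq 0$, this is negligible by Lem.~\ref{lemnegl}(ii). If $\gamma=0$, it vanishes because $L_\alpha$ is nontrivial. Now apply Lem.~\ref{lemnegl}(i). For $|S|=2$ the variety $H_S$ is a point, which gives \eqref{eqreflection}. \Endproof

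\begin{defn}\label{defconst} Let $e>0$ be even. The {\it constants of level $e$} are the elements of the group of invertible classes generated by the $\delta_c(i)[j]$ and by the $\Gamma(0,\alpha)$ with $e\alpha=0$. We write $K\sim_eK'$ if $K\approx C*K'$ for such a constant $C$, and $K\sim K'$ if this holds for some $e$. For $D=\sum n_a[a]\in\ZZ[\QQ/\ZZ]$ we set $\Gamma(D)=\prod_a\Gamma(1,a)^{n_a}$.
\end{defn}

\begin{rem}\label{remconst} By \eqref{eqreflection}, every constant is represented by an object $E*\delta_c$ with $E\in\rD(\GG_a)$. In level $2$ one can take for $E$ a twist and shift of the unit or of $\Gamma(0,\frac12)$. In both cases $P_E$ is of the form $\Lambda(i)[j]$. Indeed, for $E=\Gamma(0,\frac12)$ the motive $P_E[-1]$ is the odd part of the cohomology of $\AA^1$ relative to $\{\pm1\}$.
\end{rem}

\begin{prop}\label{propmult} For $\gamma\neq 0$ one has
$\Gamma(\gamma,\alpha)\sim_2\Gamma\big({\rm sgn}(\gamma)\sum_{\gamma a=\alpha}[a]\big)$.
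\end{prop}

\proof By \eqref{eqreflection} we may assume that $\gamma=m>0$. We describe a point $\{u_1,\ldots,u_k\}$ of $\Sym^k\GG_m$ by the coefficients of $\prod(1-u_iT)=1+c_1T+\cdots+c_kT^k$, so that $\Sym^k\GG_m=\AA^{k-1}\times\GG_m$. By \eqref{eqsym} and Lem.~\ref{lemnegl}(i),
$$\ext^2\Gamma(1,a)=\langle\AA^1\times\GG_m,-c_1,c_2,L_a(c_2)\rangle[2]\approx 0.$$
So $\Gamma(1,a)$ has convolution rank one. By \eqref{eqkummer}, $\bigoplus_{ma=\alpha}\Gamma(1,a)=\langle\GG_m,u^m,u^m,L_\alpha\rangle[1]$. Hence Lem.~\ref{lemrank} and \eqref{eqsym} give
$$\prod_{ma=\alpha}\Gamma(1,a)\approx\Big\langle\AA^{m-1}\times\GG_m,\ \sum u_i^m,\ \pm c_m^m,\ L_\alpha(c_m)\Big\rangle[m].$$
Here $\sum u_i^m=-mc_m-mQ$, where $Q$ is the coefficient of $T^m$ in $\log(1+\sum_{0<i<m}c_iT^i)$. Up to a shift, the right hand side is therefore $\delta_c*\Gamma(m,\alpha)*\langle\AA^{m-1},-mQ,1\rangle$ for some $c$.

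It remains to see that the last factor is a constant of level $2$. Put $R=1+\sum_{0<i\leq m/2}c_iT^i$, and write $[T^k]$ for the coefficient of $T^k$. Then
$$Q=[T^m]\log R+\sum_{m/2<i<m}c_i\cdot[T^{m-i}]R^{-1}.$$
This is affine linear in the $c_i$ with $i>m/2$. Its linear part vanishes exactly where $c_j=0$ for all $0<j<m/2$. If $m$ is odd, this locus is a point and $Q=0$ there. If $m$ is even, it is a line on which $Q=-c_{m/2}^2/2$. Since $\langle\AA^1,z^2,1\rangle\approx\Gamma(0,\frac12)[-1]$, Lem.~\ref{lemnegl}(i) finishes the proof. \Endproof

\section{The determinant with respect to convolution}

\subsection{Local systems of rank one.} Let $C$ be a smooth projective connected curve of genus $g_C$, let $S\subset C$ be finite, and put $C^\circ=C\setminus S$. Let $f:C^\circ\to\GG_m$ be nonconstant, and let $L$ be a rank-one local system of finite order on $C^\circ$. For $x\in S$, let $\gamma_x$ be the order of $f$ and $\alpha_x$ the exponent of $L$ at $x$. Then $|S|\geq 2$, $\gamma\neq 0$, $\sum\gamma_x=0$ and $\sum\alpha_x=0$.

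Recall the generalized Jacobian \cite{Serre}. The variety $J^k$ classifies the pairs $(\cM,\tau)$, where $\cM$ is a line bundle of degree $k$ on $C$ and $\tau$ is a nowhere vanishing section of $\cM|_S$. Rescaling $\tau$ makes $J^k$ a $T_S$-torsor over ${\rm Pic}^k(C)$. The Abel--Jacobi map
$$\Sym^kC^\circ\to J^k,\quad D\mapsto(\cO(D),1|_S),$$
has as its fibre over $(\cM,\tau)$ the set of sections of $\cM$ which restrict to $\tau$.

By Weil reciprocity, $\prod f(x_i)$ is the pullback of a unit $\tilde f$ on $J^k$ satisfying $\tilde f(zy)=z^\gamma\tilde f(y)$ for $z\in T_S$. The Abel--Jacobi map identifies $H_1(C^\circ,\ZZ)$ with $H_1(J^k,\ZZ)$, and takes a small loop around $x\in S$ to the loop of the coordinate $z_x$ of $T_S$. Hence $L^{(k)}$ is the pullback of a local system $\tilde L$ of finite order on $J^k$ whose restriction to each $T_S$-orbit is $L_\alpha$.

\begin{prop}\label{proprankone} The motive $K=f_!L[1]$ has convolution rank $N=2g_C-2+|S|$, and for some $c\in\CC^\times$
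$$\det K\approx\delta_c(1-g_C)*\prod_{x\in S}\Gamma(\gamma_x,\alpha_x).$$
\end{prop}

\proof We compute $\ext^kK$ for $k=N$ and $k=N+1$ by \eqref{eqsym}. Let $J_0^k\subseteq J^k$ be the open subset where $H^1(C,\cM(-S))=0$. Over $J_0^k$, the Abel--Jacobi map is a torsor under the vector bundle with fibres $H^0(C,\cM(-S))$. So this part of $\Sym^kC^\circ$ contributes a twist and shift of $\langle J_0^k,0,\tilde f,\tilde L\rangle$. The set $J_0^k$ is stable under $T_S$, and $z^\gamma$ is nontrivial on some one-parameter subgroup. By Lem.~\ref{lemnegl}(ii), the contribution is negligible.

By Serre duality $J_0^{N+1}=J^{N+1}$, so $\ext^{N+1}K\approx 0$. For $k=N$, the complement of $J_0^N$ is the fibre over $\cM=\Omega_C^1(S)$. The residues at the points of $S$ identify this fibre with $T_S$. The sequence
$$0\to H^0(C,\Omega^1_C)\to H^0(C,\Omega^1_C(S))\stackrel{\rm Res}{\longrightarrow}\CC^S\stackrel{\sum}{\longrightarrow}\CC\to 0$$
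is exact. Hence the part of $\Sym^NC^\circ$ lying over this fibre is a torsor under a vector bundle of rank $g_C$ on $H_S$. Therefore
$$\ext^NK\approx\langle H_S,0,cz^\gamma,L_\alpha\rangle(-g_C)[N-2g_C].$$
Since $N-2g_C=|S|-2$, the claim follows from Lem.~\ref{lemjacobi}. \Endproof

\subsection{The product formula.} We use the notation of Section~\ref{secfinite}.

\begin{thm}\label{thmproduct} Let $V$ be a local system with finite monodromy on a dense open subset of $\GG_m$. Let $e$ be an even multiple of the orders of the local monodromies of $V$ at the points of $\GG_m$. Then $\bV[1]$ has convolution rank $N(V)$, and
$$\det(\bV[1])\sim_e\Gamma(\dv(V)).$$
\end{thm}

\proof Fix the $G$-cover $\widetilde C\to\GG_m$ attached to $V$. We prove the statement, with the given $e$, for every representation of $G$.

Suppose first that the representation is induced from a one-dimensional character of a subgroup $G'$. Let $C^\circ\subseteq\widetilde C/G'$ be the complement of the points at which this character is ramified. Let $L$ be the resulting local system on $C^\circ$, and let $f:C^\circ\to\GG_m$ be the projection. The corresponding summand of the direct image of $\Lambda$ from $\widetilde C$ to $\widetilde C/G'$ equals $L$ on $C^\circ$, and its fibres at the removed points vanish. So $\bV=f_!L$ and $N(V)=-\chi(C^\circ)$.

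We apply Prop.~\ref{proprankone}. A point $x\in S$ over $\GG_m$ has $\gamma_x=0$ and $e\alpha_x=0$, so its factor is a constant of level $e$. By \eqref{eqkummer}, the points over $0$ and $\infty$ give
$$\dv(V)=\sum_{\gamma_x\neq 0}{\rm sgn}(\gamma_x)\sum_{\gamma_xa=\alpha_x}[a].$$
So the claim in this case follows from Prop.~\ref{propmult}.

In general, Brauer's theorem gives an isomorphism $V\oplus V'\simeq V''$, where $V'$ and $V''$ are direct sums of such induced representations. Hence $\bV\oplus\bV'\simeq\bV''$. The invariants $N$ and $\dv$ are additive and $N(V)\geq 0$, so Lem.~\ref{lemrank} gives the result. \Endproof

\subsection{Hypergeometric motives.} Let $D\in\ZZ[\QQ/\ZZ]$ be nonzero of degree zero. Write $D=\sum_{i=1}^m[a_i]-\sum_{i=1}^m[b_i]$ with $a_i\neq b_j$ for all $i,j$. With $j:\GG_m\setminus\{1\}\hookrightarrow\GG_m$ we put
$$\cH(D)=\prod_{i=1}^m j_!\big(L_{a_i}(t)\otimes L_{b_i-a_i}(1-t)\big)[1]\in\rD(\GG_m).$$
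The next result is the sheaf-theoretic form of Euler's integral. For (i) see \cite{KatzESDE}, Sections~3.2 and 5.3, together with the Riemann--Hilbert correspondence. For (ii) see \cite{BH}, Thm.~4.8; it is used only in the examples.

\begin{prop}\label{propkatz} (Katz; Beukers, Heckman)
\begin{enumerate}
\item[(i)] The realization of $\cH(D)$ is $j_*V(D)[1]$, where $V(D)$ is an irreducible local system of rank $m$ on $\GG_m\setminus\{1\}$. Its local monodromy has the eigenvalues of $\bigoplus L_{a_i}$ at $0$ and those of $\bigoplus L_{b_i}$ at $\infty$. At $1$ it is a nontrivial pseudoreflection with determinant $\exp(2\pi\sqrt{-1}\sum(b_i-a_i))$.
\item[(ii)] The monodromy of $V(D)$ is finite if and only if the $ua_i$ and the $ub_i$ interlace on the circle for every integer $u$ prime to their denominators.
\end{enumerate}
\end{prop}

\begin{cor}\label{corhyp} One has $\cH(D)\sim\Gamma(D)$. If $V=V(D)$ has finite monodromy, and $e$ is an even multiple of the order of its local monodromy at $1$, then
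$$\Gamma(D)\sim_e\bV.$$
\end{cor}

\proof Each factor of $\cH(D)$ comes from a local system with $N=1$ and divisor $[a_i]-[b_i]$. Likewise $N(V)=1$ and $\dv(V)=D$ by Prop.~\ref{propkatz}(i). An object of convolution rank one is its own determinant, so both claims follow from Thm.~\ref{thmproduct}. \Endproof

\section{Algebraic cycles on Dwork hypersurfaces}

\subsection{The motive of the pencil.} Let $w_1,\ldots,w_r$ be positive integers with sum $d\geq 2$, and write $x^w=\prod x_i^{w_i}$. Let $g(y_1,\ldots,y_s)$, $s\geq 0$, be a form of degree $d$ with no critical point other than the origin. Assume that $n=r+s-2\geq 1$. Consider
$$\cX\subset\PP^{n+1}\times\AA^1:\qquad W:=x_1^d+\cdots+x_r^d+\psi x^w+g(y)=0,$$
with fibres $X_\psi$. The generalized Dwork families are the case $s=0$. Let $B\subseteq\AA^1$ be the open set over which $X_\psi$ is smooth. It contains $0$.

Let $d'$ and $w_i'$ be the quotients of $d$ and $w_i$ by $\gcd(w_1,\ldots,w_r)$, and put $t=\psi^{d'}$. The group $A=\mu_d^r$ acts on $\cX$ by $(x,y,\psi)\mapsto(\zeta x,y,\zeta^{-w}\psi)$. The subgroup $A_0=\{\zeta^w=1\}$ acts on each fibre, and $A/A_0=\mu_{d'}$ is the group of the cover $\psi\mapsto t$. We identify the characters of $A$ with the tuples $\alpha\in(\frac1d\ZZ/\ZZ)^r$, so that $L_\alpha$ is the $\alpha$-part of the direct image of $\Lambda$ under the $d$-th power map of $\GG_m^r$.

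Let $\cX^\times\subset\cX$ be given by $\psi\neq 0$. Let $M_\alpha\in\rD(\GG_m)$ be the $\alpha$-part of the direct image of $\Lambda$ under the proper map $t:\cX^\times\to\GG_m$. Its restriction to $F=\CC(t)$ is a Chow motive $M_{\alpha,F}$. Over $\CC(\psi)$ this becomes the $\chi$-part of the motive of the generic fibre, where $\chi=\alpha|_{A_0}$. Finally we set
$$D_\alpha=\sum_{d'a=0}[a]-\sum_{i=1}^r\ \sum_{w_i'a=-\alpha_i}[a].$$
This divisor has degree zero.

\begin{prop}\label{proppencil} There is an $E_\alpha\in\rD(\GG_a)$ with $M_\alpha\sim_2E_\alpha*\Gamma(D_\alpha)$. If $s=0$ and $\sum\alpha_i=0$, then $M_\alpha\sim_2\Gamma(D_\alpha)$.
\end{prop}

\proof Let $Y$ be the total space of $\cO(-d)$ over $\PP^{n+1}\times\GG_m$. Then $W$ is a function on $Y$ which is linear on the fibres and vanishes exactly over $\cX^\times$. By Lem.~\ref{lemnegl}(i),
$$\langle Y,W,t\rangle\approx\langle\cX^\times,0,t\rangle(-1)[-2].$$
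Consider the closed subset of $Y$ formed by the zero section and the fibres over $x^w=0$. On it $W$ does not depend on $\psi$, so its contribution is negligible by Lem.~\ref{lemnegl}(ii). Its complement is $\big((\GG_m^r\times\AA^s)/\mu_d\big)\times\GG_m$, where $\mu_d$ acts by scalars. This complement contributes the $\mu_d$-invariant part of
$$\langle\AA^s,g,1\rangle*\Big\langle\GG_m^r\times\GG_m,\ \sum x_i^d+\psi x^w,\ \psi^{d'}\Big\rangle.$$
The morphisms used so far commute with $A$, so we may pass to $\alpha$-parts.

The map $(x,\psi)\mapsto(z_0,\ldots,z_r)=(\psi x^w,x_1^d,\ldots,x_r^d)$ is an $A$-torsor, and $\psi^{d'}=z_0^{d'}\prod_{i\geq 1} z_i^{-w_i'}$. So the $\alpha$-part of the second factor is a shift of
$$\Gamma(d',0)*\prod_{i=1}^r\Gamma(-w_i',\alpha_i)\sim_2\Gamma(D_\alpha),$$
by Prop.~\ref{propmult}. The scalars act on it through the character $\sum\alpha_i$. We take for $E_\alpha$ the part of $\langle\AA^s,g,1\rangle$ on which they act through the inverse character. If $s=0$ and $\sum\alpha_i=0$, this is the unit. \Endproof

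\subsection{Classes with finite monodromy orbit.} For $\psi\in B$, let $H^n(X_\psi,\QQ)^\fin$ be the space of classes with finite orbit under $\pi_1(B,\psi)$. Outside the primitive part of $H^n$, the cohomology of $X_\psi$ is spanned by powers of the hyperplane class. The monodromy representation is semisimple (\cite{Hodge2}, 4.2.6).

\begin{lem}\label{leminv} The space $H^n_\prim(X_\psi,\QQ)$ contains no nonzero invariants of $\pi_1(B,\psi)$. Consequently the primitive part of the realization of $M_{\alpha,F}$ has no Kummer constituent.
\end{lem}

\proof The variety $\cX$ is smooth. Indeed, at a singular point $\partial_\psi W=x^w$ vanishes, so $x_i\partial_{x_i}W=0$ gives $x=0$, and then $y=0$. By the global invariant cycle theorem (\cite{Hodge2}, 4.1.1), the invariants in $H^n(X_0)$ are the image of the part of weight $n$ of $H^n(\cX)$. This part is dual to the quotient of weight $n+2$ of $H_c^{n+2}(\cX)$. We claim that $A$ acts trivially on it.

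Let $O\subset\PP^{n+1}$ be given by $x^w\neq 0$, and let $Z=X_0\setminus O$. Then $\cX$ is the disjoint union of a copy of $O$ and of $Z\times\AA^1$. This gives an exact sequence
$$H_c^{n+2}(O)\to H_c^{n+2}(\cX)\to H^n(Z)(-1).$$
On $O$ the group $A$ acts through a connected torus, so it acts trivially on the first term. The variety $Z$ is the union of the smooth hypersurfaces $Z_i=X_0\cap\{x_i=0\}$ of dimension $n-1$. The quotient of weight $n$ of $H^n(Z)$ embeds in $\bigoplus H^n(Z_i)$ (\cite{Hodge3}, 8.2.5), which is spanned by powers of the hyperplane classes. This proves the claim.

So the monodromy invariants lie in $H^n(X_0)^A$. This space has no primitive part, because the quotient of $X_0$ by the first factor of $A$ is $\PP^n$. Finally, a Kummer constituent pulls back to a Kummer local system in $\psi$ which is unramified at $0\in B$. It is then trivial, and semisimplicity would give an invariant class. \Endproof

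We call $\alpha$ {\it finite} if $D_\alpha\neq 0$ and $V(D_\alpha)$ has finite monodromy.

\begin{prop}\label{propfinite} Let $\alpha$ be a character of $A$ and let $\chi=\alpha|_{A_0}$.
\begin{enumerate}
\item[(i)] If $\alpha$ is finite, then $H^n_\prim(X_\psi,\Lambda)_\chi$ has finite monodromy. Otherwise it contains no nonzero class with finite orbit.
\item[(ii)] If $\alpha$ is finite, then $M_{\alpha,F}$ is a direct summand of a Chow motive
\begin{equation}\label{eqsummand} (P\otimes V)\oplus\bigoplus_a(P_a\otimes L_a).\end{equation}
Here $V$ is a translate of $V(D_\alpha)$, the sum is finite, and $P,P_a\in{\rm Chow}(\CC)$.
\item[(iii)] If moreover $s=0$, then $P$ can be taken to be a sum of motives $\Lambda(i)[2i]$.
\end{enumerate}
\end{prop}

\proof (i) By Prop.~\ref{proppencil}, Cor.~\ref{corhyp} and Rem.~\ref{remconst}, we have $M_\alpha\approx E\boxtimes K$. Here $K$ is a translate of $\cH(D_\alpha)$ if $D_\alpha\neq 0$, and is supported at a point if $D_\alpha=0$. Apply $\Phi$, pass to the Betti realization, and restrict to a small open subset of $\GG_m$. By Lem.~\ref{lemphi}, every irreducible constituent of the cohomology of $M_\alpha$ is Kummer or a translate of $V(D_\alpha)$. By Lem.~\ref{leminv} and semisimplicity, the primitive part is zero if $D_\alpha=0$, and is a direct sum of copies of this translate otherwise. An irreducible representation with infinite image has no nonzero vector with finite orbit. Finiteness of orbits is not affected by the finite cover $\psi\mapsto t$, so (i) follows.

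(ii) By Prop.~\ref{proppencil} and the second part of Cor.~\ref{corhyp}, we have $M_\alpha\approx E\boxtimes\bV$ for some $E\in\rD(\GG_a)$ and some translate $V$ of $V(D_\alpha)$. Apply $\Phi$ and restrict to $F$. By Lem.~\ref{lemphi}, $M_{\alpha,F}$ lies in the thick subcategory generated by $P_E\otimes V$ and by the $P'\otimes L_a$ with $P'\in{\rm Chow}(\CC)$. Since Chow motives generate $\rD(\CC)$, Lem.~\ref{lemweight} gives (ii).

(iii) If $s=0$, the scalars in $A$ act trivially on $\cX$. So we may assume that $\sum\alpha_i=0$, since otherwise $M_\alpha=0$. Writing $D_\alpha=\sum[a_i]-\sum[b_i]$, we find in $\QQ/\ZZ$
$$\sum b_i-\sum a_i=\sum_{i=1}^r\Big(-\alpha_i+\frac{w_i'-1}{2}\Big)-\frac{d'-1}{2}=\frac{1-r}{2}.$$
By Prop.~\ref{propkatz}(i), the local monodromy of $V(D_\alpha)$ at $1$ is a pseudoreflection of finite order with determinant $\pm1$. Hence it has order two, and Cor.~\ref{corhyp} applies with $e=2$. Together with the second part of Prop.~\ref{proppencil}, this shows that $E$ in the proof of (ii) may be taken to represent a constant of level $2$. By Rem.~\ref{remconst} we can then arrange that $P_E=\Lambda(i)[j]$. Now apply Lem.~\ref{lemweight} to $V(i)[2i]$ and the $P'\otimes L_a$. \Endproof

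\subsection{The Hodge and Tate conjectures.}\label{sechodge} We use the specialization of cycles in the following form (\cite{Fulton}, Sections~10.1 and 20.3). Let $Y$ be smooth and projective over $\CC$, and let $B'$ be the normalization of $B$ in a finite extension $F'$ of $\CC(\psi)$. A cycle on $\cX_{F'}\times Y$ specializes to a cycle class on $X_b\times Y$ for every $b\in B'$. Specialization respects rational equivalence and composition of correspondences. The cohomology classes of the specializations are flat in $b$.

\begin{thm}\label{thmmain} Let $X_\psi$ be any smooth member of a generalized Dwork family. Then $H^n(X_\psi,\QQ)^\fin$ is spanned by classes of algebraic cycles.
\end{thm}

\proof A rational class which is a $\Lambda$-linear combination of cycle classes is a $\QQ$-linear combination of them. By Prop.~\ref{propfinite}(i), it therefore suffices to show that $H^n_\prim(X_\psi,\Lambda)_\chi$ is spanned by algebraic classes when $\chi=\alpha|_{A_0}$ and $\alpha$ is finite.

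By Prop.~\ref{propfinite}(ii) and (iii), there is a split surjection from a motive \eqref{eqsummand} to $M_{\alpha,F}$, where $P$ is a sum of motives $\Lambda(i)[2i]$. Over a dense open subset of $\GG_m$, it induces a surjection of local systems onto the primitive cohomology of $M_\alpha$. By Lem.~\ref{leminv}, this surjection vanishes on the cohomology of each $P_a\otimes L_a$. So the cohomology of $P\otimes V$ already maps onto the primitive part.

Over a finite extension $F'$ of $\CC(\psi)$, the motive $P\otimes V$ is a sum of motives $\Lambda(i)[2i]$. A morphism from such a motive to $h(\cX_{F'})$ is an algebraic cycle with coefficients in $\Lambda$. Subtracting multiples of a power of the hyperplane class, we obtain cycles on $\cX_{F'}$ whose specializations span $H^n_\prim(X_b,\Lambda)_\chi$ for general $b\in B'$. By flatness they span it for every $b\in B'$, and $B'\to B$ is surjective. \Endproof

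\begin{cor}\label{corhodge} Consider a generalized Dwork family.
\begin{enumerate}
\item[(i)] The Hodge conjecture holds for $X_\psi$ for all $\psi\in B$ outside a countable set.
\item[(ii)] Fix a prime $\ell$ and an integer $k$. For all but finitely many $\psi\in B(\overline\QQ)$ of degree at most $k$ over $\QQ$, every $\ell$-adic Tate class on $X_\psi$, over any number field containing $\psi$, is a $\QQ_\ell$-linear combination of cycle classes.
\end{enumerate}
\end{cor}

\proof Only the primitive cohomology for even $n$ has to be considered.

(i) The locus in the universal cover of $B$ where a given rational class is of Hodge type is an analytic subset, so it is discrete or everything. Hence, for $\psi$ outside a countable set, every Hodge class on $X_\psi$ remains of Hodge type under all parallel transports. The monodromy then preserves the lattice of primitive integral Hodge classes. The intersection form is definite on this lattice, so all orbits in it are finite. Now apply Thm.~\ref{thmmain}.

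(ii) The family is defined over $\QQ$. By the theorem of Cadoret and Tamagawa (\cite{CT}, Thm.~1.1), for all but finitely many $\psi$ of degree at most $k$, the image of the Galois group of $\QQ(\psi)$ on $H^n(X_{\psi,\overline\QQ},\QQ_\ell(n/2))$ is open in the image of $\pi_1(B_\QQ)$. For such $\psi$, a Tate class has finite orbit under the geometric monodromy. The classes with finite orbit are the invariants of the identity component of the algebraic monodromy group. So the Tate class lies in $H^n(X_\psi,\QQ)^\fin\otimes\QQ_\ell$, and Thm.~\ref{thmmain} applies. Every cycle over $\CC$ is homologous to one over $\overline\QQ$, and averaging descends to the given number field. \Endproof

\begin{rem}\label{remexamples} For $s=0$, the space $H^n_\prim(X_0,\Lambda)$ is a sum of lines indexed by the $\alpha$ with all $\alpha_i\neq 0$ and $\sum\alpha_i=0$ (\cite{Shioda}). By Prop.~\ref{propfinite}(i) and Thm.~\ref{thmmain}, the number of finite characters among them is the dimension of the space of primitive algebraic classes on the very general member. In the Dwork family proper, $D_\alpha$ is the sum of the residues missed by the $-\alpha_i$, minus the sum of the repeated ones. So Prop.~\ref{propkatz}(ii) applies directly.
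\begin{enumerate}
\item[(i)] For $d=4$, the hypergeometric ranks $1$ and $2$ contribute $12+6=18$ classes.
\item[(ii)] For $d=6$, the ranks $1$, $2$ and $3$ contribute $360+720+90=1170$ classes.
\item[(iii)] For $d=30$, let $\alpha$ omit $0,\frac12,\pm\frac13,\pm\frac15,\pm\frac25$, contain the eight residues of order $30$ twice, and contain all other residues once. Then $V(D_\alpha)$ has the Weyl group of $E_8$ as its monodromy group (\cite{BH}, Table~8.3).
\end{enumerate}
\end{rem}

We now allow an arbitrary $g$. Classes with finite orbit then need not be of Hodge type, but their motive is constant.

\begin{thm}\label{thmvar} Let $g$ be arbitrary, and fix a path in $B$ from $\psi$ to $\psi'$. If $\alpha$ is finite and $\chi=\alpha|_{A_0}$, then there is an isomorphism of Chow motives $h(X_\psi)_\chi\simeq h(X_{\psi'})_\chi$ which induces the parallel transport. Consequently, the parallel transport
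$$H^n(X_\psi,\QQ)^\fin\to H^n(X_{\psi'},\QQ)^\fin$$
is induced by an algebraic correspondence with rational coefficients.
\end{thm}

\proof Choose a finite extension $F'$ of $\CC(\psi)$ which trivializes the local systems in \eqref{eqsummand}. By Prop.~\ref{propfinite}(ii), there are a motive $P\in{\rm Chow}(\CC)$ and correspondences
$$u:h(\cX_{F'})_\chi\to P_{F'},\qquad v:P_{F'}\to h(\cX_{F'})_\chi,\qquad vu={\rm id}.$$
Let $u_b,v_b$ be their specializations at $b\in B'$. Lift the path to a path from $b$ to $b'$ in $B'$, and let $\tau$ be the parallel transport. Flatness gives $u_{b'}\tau=u_b$ on cohomology, so $v_{b'}u_b$ induces $\tau$.

The endomorphisms $u_{b'}v_{b'}$ and $u_bv_b$ of $P$ are algebraically equivalent. Hence $(v_bu_{b'})(v_{b'}u_b)$ is algebraically equivalent to the identity. A self-correspondence which is algebraically equivalent to zero is nilpotent (\cite{Voevodsky}, \cite{Voisin}), so this composite is invertible. The same holds in the other order, and therefore $v_{b'}u_b$ is an isomorphism.

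Summing over the $\chi$ and using Prop.~\ref{propfinite}(i), we obtain a correspondence with coefficients in $\Lambda$ which induces $\tau$ on the primitive classes with finite orbit. A product of powers of the hyperplane classes corrects it on the remaining line. Since $\tau$ is rational, we may apply a $\QQ$-linear retraction $\Lambda\to\QQ$ to the coefficients. \Endproof

\begin{cor}\label{cormany} Let $m_1,\ldots,m_k$ be monomials of degree $d$ in pairwise disjoint subsets of the variables $x_0,\ldots,x_{n+1}$. If the Hodge conjecture holds for the Fermat hypersurface of degree $d$ and dimension $n$, then it holds for
$$x_0^d+\cdots+x_{n+1}^d+\psi_1m_1+\cdots+\psi_km_k=0$$
for very general $(\psi_1,\ldots,\psi_k)$.
\end{cor}

\proof The smooth members are parametrized by a product $B_1\times\cdots\times B_k$ of open subsets of $\AA^1$ containing $0$. As in Cor.~\ref{corhodge}(i), a Hodge class on a very general member has finite orbit and remains of Hodge type under all parallel transports. Transport it to the Fermat hypersurface by moving the $\psi_j$ to $0$ one at a time. It is algebraic there by assumption. Each step takes place in a pencil to which Thm.~\ref{thmvar} applies, so we can transport it back by algebraic correspondences. \Endproof

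\begin{rem} The main theorem of the preprint \cite{OpenAI1} states that every rational Hodge class on a complex abelian variety with complex multiplication is algebraic. By the inductive structure of Shioda and Katsura \cite{SK}, the motive of a Fermat hypersurface is a summand of a sum of Tate twists of motives of powers of the Fermat curve. The Jacobian of this curve has complex multiplication. So that theorem supplies the hypothesis of Cor.~\ref{cormany} for all $d$ and $n$. This is the only place where it is used.
\end{rem}

\end{document}
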